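\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\dd}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ord}{\operatorname{ord}}
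\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Der}{\operatorname{Der}}

\begin{document}
\title{Uniruledness of exceptional and fixed divisors of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\cF$ be a complex algebraic foliation. We prove that every exceptional divisor of positive log discrepancy, and every component of the negative part of $K_\cF$, is covered by rational curves tangent to $\cF$. The rank, the dimension and the singularities are arbitrary. The same argument shows that exceptional divisors over log terminal fourfolds are uniruled in every characteristic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and the result in its simplest form}

A divisor which can be contracted onto a smooth variety is ruled, by a theorem of Abhyankar \cite{Ab}. Over a singular variety this fails, as the cone over an elliptic curve shows.

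\smallskip
What decides is the canonical class. In characteristic zero, Hacon \& McKernan \cite{HM} proved Shokurov's rational connectedness conjecture. Their work implies that exceptional divisors of positive log discrepancy are uniruled. The global counterpart is due to Takayama \cite{Ta} and to Boucksom, Broustet \& Pacienza \cite{BBP}: the non-nef locus of a pseudo-effective canonical divisor is uniruled, and so is the augmented base locus of a big one. These proofs rest on the extension of pluricanonical forms by vanishing theorems, or on the minimal model program.

\smallskip
A foliation $\cF$ also has a canonical divisor $K_\cF$, and it is expected to have a minimal model program which contracts rational curves tangent to the leaves. See the survey of Cascini \& Spicer \cite{CS2}. This expectation predicts a positive answer to two questions.

\smallskip\noindent
{\bf Exceptional Divisor Problem.} \emph{Is an exceptional divisor of positive log discrepancy for $\cF$ covered by contracted rational curves tangent to $\cF$?}

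\smallskip\noindent
{\bf Fixed Divisor Problem.} \emph{When $K_\cF$ is pseudo-effective, is each component of the negative part of its divisorial Zariski decomposition covered by rational curves tangent to $\cF$?}

\smallskip
On surfaces, McQuillan \cite{Mc1} showed that the negative part of a relatively minimal foliation consists of chains of invariant rational curves. The curves of the augmented base locus are described in \cite{Mc1,CF}. In higher dimension the answers known to us come from the minimal model program, under assumptions on the singularities. The program has been developed for foliations of rank one \cite{Mc2}, on threefolds \cite{CS1,CS2}, and for algebraically integrable foliations \cite{CHLX}. For other foliations one has the theorems of Bogomolov \& McQuillan \cite{BM} and of Campana \& P\u{a}un \cite{CP}. They produce rational curves on a divisor once the induced canonical class is known not to be pseudo-effective. That property usually becomes visible only after other divisors have been contracted, and the vanishing theorems which circumvent this for varieties fail for foliations.

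\medskip
We solve both problems in every rank and dimension. Write $a(E)$ for the discrepancy of a divisor $E$ with respect to $\cF$. Put $\ve(E)=0$ if $E$ is invariant and $\ve(E)=1$ otherwise, so that the log discrepancy is $a(E)+\ve(E)$. Here is Theorem \ref{thm:main} in the case without boundary.

\begin{theorem}\label{thm:simple}
Let $\cF$ be a foliation on a normal complex variety $X$, with $K_\cF$ a $\Q$-Cartier divisor.

i) Every exceptional divisor $E$ over $X$ with $a(E)+\ve(E)>0$ is covered by rational curves which are tangent to $\cF$ and contracted in $X$.

ii) If $X$ is projective and $K_\cF$ is pseudo-effective, every component of the negative part of $K_\cF$ is covered by rational curves tangent to $\cF$.

iii) If $X$ is projective and $K_\cF$ is big, the same holds for every non-invariant prime divisor contained in $\bB_+(K_\cF)$.
\end{theorem}

Neither $X$ nor $\cF$ is assumed log canonical. The inequality in i) cannot be relaxed (Remark \ref{rem:sharp}). In higher codimension we obtain the following (Corollary \ref{cor:invariant}).

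\smallskip\noindent
{\bf Corollary.} \emph{Let $X$ be smooth and projective and $K_\cF$ pseudo-effective. An invariant subvariety of the non-nef locus of $K_\cF$, if not contained in the singular locus of $\cF$, is covered by rational curves tangent to $\cF$.}

\smallskip
We make no claim about the other components of higher codimension, nor about rational chain connectedness of fibres.

\smallskip
The proof uses no Kodaira-type vanishing theorem, and for $\cF=T_X$ it also works in positive characteristic. There it shows that an exceptional divisor of positive log discrepancy is uniruled as soon as its own function field has a smooth projective model (Theorem \ref{thm:charp}). For divisors over fourfolds this condition always holds.

\medskip
The method is to blow up until $E$ appears and to study the initial forms along $E$ of the pluricanonical sections. A Wronskian of such sections, taken along the leaves, is again a pluricanonical section, with extra copies of $K_\cF$. If $E$ is not covered by tangent rational curves, this operation can be repeated indefinitely, and it yields sections which vanish too little along $E$. The iteration is modelled on Siu's induction \cite{Si}, with Wronskians in place of the extension theorem. Wronskians in several variables are classical; see \cite{Et} for other applications to foliations. The transcendental directions of the leaves are handled by an interpolation estimate. It combines a dimension count, as in Bost \cite{Bo} and \cite{BM}, with the gap and differentiation argument of Ein, K\"uchle \& Lazarsfeld \cite{EKL}. Related estimates on algebraic groups are due to Fischler \& Nakamaye \cite{FN}.

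\medskip
Section \ref{sec:setting} fixes the vocabulary and states the results we quote. Section \ref{sec:wronskian} treats Wronskians and Section \ref{sec:interpolation} proves the interpolation estimate. Section \ref{sec:cone} combines them into a stability property of a convex cone attached to $E$. The main result is deduced in Section \ref{sec:main}. Appendix \ref{sec:charp} deals with positive characteristic.

\section{Setting - Foliations, discrepancies and base loci}\label{sec:setting}

Until the appendix, a \emph{variety} is integral and quasi-projective over $\C$. Sections of divisors are viewed as rational functions. If $U,U'$ are vector spaces of functions, $UU'$ is the span of the products and $U^e$ is the $e$-fold product.

\medskip
A \emph{foliation} $\cF$ of rank $r$ on $X$ is an $r$-dimensional $\C(X)$-subspace of $\Der\C(X)$ closed under the Lie bracket. On each normal model it defines a saturated subsheaf of the tangent sheaf, which is a sub-bundle outside a \emph{singular locus} of codimension at least two.

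Functions $z=(z_1,\ldots,z_r)$ in $\C(X)$ are \emph{leaf coordinates} if their differentials form a basis of the dual of $\cF$. The dual basis $\dd_1,\ldots,\dd_r$ of $\cF$ consists of commuting derivations. The coordinates are \emph{adapted} to a prime divisor $P$ if the $z_i$ lie in the local ring of $P$ and the $\dd_i$ preserve it. Every prime divisor of a normal model has adapted leaf coordinates.

Leaf coordinates $z$ determine a \emph{canonical divisor} $K_\cF$ on each normal model. Its coefficient along $P$ is $\ord_P\det(\dd'_iz_j)$, where $z'$ is adapted to $P$. Changing $z$ changes $K_\cF$ by a principal divisor.

\smallskip\noindent
{\bf Standing notations.} \emph{The variety $X$ is normal of dimension at least two, $\cF$ has rank $r\geq1$, and $\Delta$ is an effective $\Q$-divisor such that $D:=K_\cF+\Delta$ is $\Q$-Cartier. A prime divisor $E$ over $X$ is realized as a smooth divisor on a projective resolution $\pi:Y\to X$.}

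\smallskip
The \emph{discrepancy} $a(E)$ is the coefficient of $E$ in $K_{\cF,Y}-\pi^*D$. The elements of $\cF$ which are regular at the generic point of $E$ and tangent to $E$ restrict to a foliation $\cF_E$ on $E$, of rank $r-\ve(E)$. Given a morphism $X\to T$, we say that $\cF_E$ is \emph{uniruled over $T$} if through a general point of $E$ there passes a rational curve tangent to $\cF_E$ and mapped to a point of $T$. We omit $T$ when it is a point.

\medskip
Let $X$ be projective over an affine variety $T$. The divisor $D$ is \emph{big} if it is $\Q$-linearly equivalent to the sum of an ample and an effective $\Q$-divisor. In that case
$$\sigma_E(D):=\inf\{\ord_E\pi^*D' : 0\leq D'\sim_\Q D\}.$$
If $X=T$, then $D$ is always big and $\sigma_E(D)=0$. If $T$ is a point and $D$ is pseudo-effective, one sets $\sigma_E(D):=\lim_{\eta\to0^+}\sigma_E(D+\eta H)$ with $H$ ample. The \emph{negative part} of $D$ is $\sum\sigma_P(D)P$, the sum being over the prime divisors of $X$ \cite{Na}. We write $\bB_+$ for the augmented base locus and $\bB_-$ for the non-nef locus \cite{ELMNP1}.

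\medskip
We quote four results. The first one is the existence of the algebraic part of a foliation.

\begin{theorem}[{\cite[Section 2]{LPT}}]\label{thm:algpart}
Let $\cG$ be a foliation on a variety $E$. There are a dominant rational map $\psi:E\dashrightarrow B$ with irreducible general fibres and a foliation $\cG_B$ on $B$ such that $\cG$ is the pull-back of $\cG_B$, and no algebraic curve through a very general point of $B$ is tangent to $\cG_B$.
\end{theorem}

\begin{theorem}[\cite{BDPP}]\label{thm:bdpp}
A smooth projective variety which is not uniruled has pseudo-effective canonical divisor.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.6]{KK}}]\label{thm:semigroup}
Let $\Sigma\subset\Z^n$ be a semigroup generating the group $\Z^n$, and let $\cC$ be the closed convex cone it spans. Let $\cC'$ be a closed convex cone without lines, such that $\cC'\setminus\{0\}$ lies in the interior of $\cC$. Then all but finitely many points of $\cC'\cap\Z^n$ belong to $\Sigma$.
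\end{theorem}

\begin{theorem}[{\cite[Theorem 5.7]{ELMNP2}}]\label{thm:restricted}
Let $G$ be a big $\R$-divisor on a smooth projective variety $Y$, and let $E$ be an irreducible component of $\bB_+(G)$. The restricted volume $\vol_{Y|E}(G')$ tends to $0$ when the $\Q$-divisor $G'$ tends to $G$.
\end{theorem}

We also use the following consequence of Serre's theorem. If $\Lambda\subset H^0(F,G)$ defines a closed embedding of the projective variety $F$, then $\Lambda^e=H^0(F,eG)$ for all large $e$. This applies to the product of a base point free system and a very ample one.

\section{Wronskians along the leaves}\label{sec:wronskian}

For $k\geq0$ let
$$N(r,k):=\binom{k+r}{r},\qquad M(r,k):=\sum_{\alpha\in\N^r,\,|\alpha|\leq k}\alpha_1=\frac{k}{r+1}\,N(r,k).$$
We abbreviate them to $N$ and $M$. Given leaf coordinates $z$, put $\dd^{[\alpha]}=\dd^\alpha/\alpha!$. The \emph{Wronskian} of $N$ rational functions is
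$$W^z_k(f_1,\ldots,f_N):=\det\big(\dd^{[\alpha]}f_j\big)_{|\alpha|\leq k,\ 1\leq j\leq N}.$$
Its sign plays no role and will be ignored. For a foliation of rank zero, $N=1$ and the Wronskian of $f$ is $f$.

\begin{lemma}\label{lem:wronskian}
Let $z'$ be other leaf coordinates and let $J=\det(\dd_iz'_j)$.

i) $W^z_k(hf_1,\ldots,hf_N)=h^N\,W^z_k(f_1,\ldots,f_N)$ for every function $h$.

ii) $W^z_k=J^M\,W^{z'}_k$.

iii) The Wronskian $W_k^z$ of the monomials $z'^\alpha$, $|\alpha|\leq k$, is $J^M$.
\end{lemma}
\begin{proof}
The Wronskian is the determinant of the Taylor polynomials $\sum\dd^{[\alpha]}f_j\,u^\alpha$ in $\C(X)[u]/(u)^{k+1}$. Multiplication by the Taylor polynomial of $h$ is triangular with diagonal entries $h$, which gives i). The Taylor polynomials for $z$ and $z'$ differ by a substitution whose linear part is the Jacobian matrix. This substitution is block triangular, and its diagonal blocks are the symmetric powers of that matrix. Its determinant is therefore $J^M$, which gives ii). Point iii) follows, since for $z=z'$ the matrix is unitriangular.
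\end{proof}

For $p\in\N$ let $H_p:=\{f\in\C(X):\dv f+pD\geq0\}\cup\{0\}$, where $K_\cF$ is defined by means of $z$.

\begin{lemma}\label{lem:regular}
If $f_1,\ldots,f_N$ belong to $H_p$, then $W^z_k(f_1,\ldots,f_N)$ belongs to $H_{Np+M}$.
\end{lemma}
\begin{proof}
Let $P$ be a prime divisor of $X$, let $\delta$ be its coefficient in $D$, and let $z'$ be adapted to $P$. Factoring out an $f_j$ of least order, point i) above gives $\ord_PW^{z'}_k\geq-Np\delta$. By ii), $W_k^{z'}=\det(\dd'_iz_j)^MW^z_k$. The order of this determinant is the coefficient of $P$ in $K_\cF$, which is at most $\delta$ because $\Delta\geq0$.
\end{proof}

\section{Interpolation on transcendental sub-manifolds}\label{sec:interpolation}

Let $L$ be a connected, locally closed complex sub-manifold of $\C^n$. A property holds at a \emph{very general} point of $L$ if it holds outside a countable union of proper closed analytic subsets. Let $\cP_q$ be the space of polynomials on $\C^n$ of degree at most $q$. For $y\in L$, let $\kappa_y(k)$ be the least $q$ such that $\cP_q\to\cO_{L,y}/\fm_y^{k+1}$ is onto. Of course $\kappa_y(k)\leq k$.

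\begin{proposition}\label{prop:interpolation}
Suppose that $L$ contains no branch of an algebraic curve through a very general point. Then $\kappa_y(k)=o(k)$ at a very general point $y$ of $L$.
\end{proposition}
\begin{proof}
We argue by induction on $l=\dim L$, the case $l=0$ being clear. For given $q$ and $k$, surjectivity fails on a closed analytic subset. Hence a very general point minimizes $\kappa_y(k)$ for all $k$ at once. It is therefore enough to find, for each integer $C\geq1$, one point $y$ with $\limsup\kappa_y(k)/k\leq1/C$.

Fix $x_0\in L$ and work in the germ of $L\times L$ at $(x_0,x_0)$, with variables $(x,y)$. Let $\cA_q$ be the set of germs $\sum c_i(x)f_i(y)$ with $c_i\in\cO_{L,x_0}$ and $f_i\in\cP_q$. Each $\cA_q$ is stable under the derivations $\dd_{x_1},\ldots,\dd_{x_l}$, and $\cA:=\bigcup\cA_q$ is a ring.

\smallskip\noindent
{\bf Step 1.} \emph{A gap.}
For an integer $\lambda\geq1$, let $\cZ_\lambda$ be the common zero set of all $\Phi\in\cA_q$, $q\geq1$, which vanish to order at least $\lambda q$ along the diagonal. These analytic germs contain the diagonal and increase with $\lambda$.

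The Zariski closure of $L$ has dimension greater than $l$. Otherwise $L$ would contain an open piece of it, hence branches of algebraic curves through all points of an open set. Thus $\dim\cP_q|_L\geq\binom{q+l+1}{l+1}$. Vanishing to order $\lambda q$ along the diagonal imposes only $O(q^l)$ linear conditions over $\cO_{L,x_0}$. So $\dim\cZ_\lambda<2l$.

Choose an increasing chain of irreducible components of $\cZ_C,\cZ_{2C},\ldots,\cZ_{(l+1)C}$, all containing the diagonal. Their dimensions lie between $l$ and $2l-1$, so two consecutive ones coincide. We obtain $\lambda$ and a component $\cZ$ of $\cZ_{\lambda+C}$ which contains the diagonal and is contained in $\cZ_\lambda$.

By Noetherianity, and after taking powers, $\cZ_{\lambda+C}$ is the zero set of finitely many germs $\Phi_i$ in a single $\cA_q$, vanishing to order at least $(\lambda+C)q$ along the diagonal. For $|\alpha|\leq Cq$ the germ $\dd_x^\alpha\Phi_i\in\cA_q$ still vanishes to order at least $\lambda q$ there. Therefore
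\begin{equation}\label{eq:vanish}
\dd_x^\alpha\Phi_i=0\ \text{ on }\cZ\qquad\text{for }|\alpha|\leq Cq .
\end{equation}

Take a small irreducible representative of $\cZ$. As it contains the diagonal, both projections $\cZ\to L$ have generic rank $l$. Call a point of $\cZ$ \emph{good} if near it $\cZ$ is smooth, is the zero set of the $\Phi_i$, and submerges onto both factors. Good points form a dense open set. Near a good point there are coordinates $(x',x'',y)$ in which $\cZ=\{x''=0\}$. So (\ref{eq:vanish}) shows that each $\Phi_i$ vanishes to order at least $Cq$ along $\cZ$ there.

\smallskip\noindent
{\bf Step 2.} \emph{Near a general point, the ideal of $\cZ$ is generated by elements of $\cA$.}
Let $\fp\subset\cA$ be the ideal of the germs vanishing on $\cZ$. Take $\Psi_1,\ldots,\Psi_c\in\fp$, with $c$ maximal, such that some $c\times c$ minor $\Theta$ of their Jacobian matrix in $x$ is not in $\fp$. We may assume that $\Theta$ involves $x_1,\ldots,x_c$. For $c<i\leq l$ define a vector field $\xi_i$ by
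$$\xi_i\Phi:=\det\frac{\dd(\Psi_1,\ldots,\Psi_c,\Phi)}{\dd(x_1,\ldots,x_c,x_i)} .$$
It preserves $\cA$, and by the maximality of $c$ it preserves $\fp$.

Near a good point where $\Theta\neq0$, the set $\cZ':=\{\Psi=0\}$ is a manifold containing $\cZ$. The $\xi_i$ span the tangent spaces to the fibres of the second projection $\cZ'\to L$, and each nearby fibre meets $\cZ$. All iterated derivatives of the $\Phi_j$ by the $\xi_i$ vanish on $\cZ$, so the $\Phi_j$ vanish on these fibres. Hence $\cZ'=\cZ$ near the point, and the $\Psi_j$ generate the ideal of $\cZ$.

\smallskip\noindent
{\bf Step 3.} \emph{The induction.}
By Baire's theorem there is a good point $(x,y_0)$ with $\Theta\neq0$ such that $y_0$ avoids the countable union of analytic sets in the hypothesis. Let $L'$ be a small connected neighbourhood of $y_0$ in $\{y:(x,y)\in\cZ\}$. It is a sub-manifold of dimension less than $l$, and it satisfies the hypothesis of the proposition. Fix a very general $y\in L'$, and write $\cO=\cO_{L,y}$ and $\fm=\fm_y$.

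The ideal $I$ of $L'$ in $\cO$ is generated by the polynomials $\Psi_j(x,\cdot)$, say of degree at most $q_0$. The polynomials $\Phi_i(x,\cdot)\in\cP_q$ generate an ideal $J$ with
$$I^\nu\subset J\subset\fm^{Cq}$$
for some $\nu$. By induction, $\cO=\cP_{q'}+I+\fm^{k+1}$ with $q'=o(k)$. Multiplying by products of generators of $I$ gives $I^i\subset\cP_{q'+iq_0}+I^{i+1}+\fm^{k+1}$ for all $i$. Hence
$$\cO=\cP_{q'+\nu q_0}+J+\fm^{k+1}.$$
In the same way, $\cO=\cP_{q'+\nu q_0+iq}+J^i+\fm^{k+1}$ for all $i$. For $i=\lceil(k+1)/(Cq)\rceil$ we have $J^i\subset\fm^{k+1}$, and so $\kappa_y(k)\leq k/C+o(k)$.
\end{proof}

\section{The cone of initial forms along a divisor}\label{sec:cone}

In this whole section we work under the following assumption.

\smallskip\noindent
{\bf Hypothesis.} \emph{The variety $X$ is projective over an affine variety $T$ and $D$ is big. The dimension of $E$ exceeds that of its image in $T$, and $\cF_E$ is not uniruled over $T$.}

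\smallskip
We write $\ve=\ve(E)$ and $v=\ord_E$, and we fix $t\in\C(X)$ with $v(t)=1$.

\subsection{Coordinates and initial forms}
Let $\cG\subset\cF_E$ consist of the derivations which kill the functions coming from $\cO(T)$. Let $\psi:E\dashrightarrow B$ be the map given by Theorem \ref{thm:algpart}. The functions of $\cO(T)$ descend to $B$.

The foliation $\cF_E$ contains the derivations of $\C(E)$ over $\C(B)$. Its image in $\C(E)\otimes\Der\C(B)$ is stable under them, and their field of constants is $\C(B)$. So this image is defined over $\C(B)$. In other words, $\cF_E$ is the pull-back of a foliation $\cF_B$, and $\cG_B$ is the part of $\cF_B$ which kills $\cO(T)$.

Choose leaf coordinates $y=(y_1,\ldots,y_s)$ for $\cF_B$ such that $y_1,\ldots,y_{s'}$ come from $\cO(T)$ and $\cG_B$ is the common kernel of their differentials. Choose a transcendence basis $x=(x_1,\ldots,x_d)$ of $\C(E)$ over $\C(B)$. Then $(x,y)$ are leaf coordinates for $\cF_E$, so that $r=d+s+\ve$. The $\dd_{x_i}$ kill $\C(B)$, and the $\dd_{y_i}$ extend the corresponding derivations of $\C(B)$.

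Lift $(x,y)$ to the local ring of $E$ in $Y$, and append $t$ if $\ve=1$. This gives leaf coordinates $z$ for $\cF$ adapted to $E$, which we use to define $K_\cF$. Then $\ord_E\pi^*D=-a(E)$, and
\begin{equation}\label{eq:mu}
\mu:=\inf\{v(f)/p:\ p\geq1,\ 0\neq f\in H_p\}=\sigma_E(D)+a(E).
\end{equation}

Shrink $B$ to a smooth affine variety in some $\C^n$, with a morphism to $T$, on which the $y_i$ and $\dd_{y_i}$ are regular. Choose an affine open set $E^\circ\subset E$ on which $\psi$ is a smooth morphism and on which $x$, $y$ and their dual derivations are regular. We also require that $E^\circ$ miss the components of $\pi^*D$ and of $\dv t$ other than $E$. Fix a finite dimensional space $V\subset\cO(E^\circ)$ which generates this algebra and contains $1$ and the coordinates of $B\subset\C^n$.

For $p,q\in\N$ and $m\in\Z$ put
$$R_{p,m}:=\{(f/t^m)|_E:\ f\in H_p,\ v(f)\geq m\},\qquad U_{p,m,q}:=\{f:\ fV^q\subset R_{p,m}\}.$$
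These are $\cO(T)$-submodules of $\cO(E^\circ)$. Multiplication adds the indices.

\smallskip
Choose a very general point $o\in B$. We may assume three things.

a) The fibre $\psi^{-1}(o)$ is irreducible and not uniruled. This is possible because $\cF_E$ is not uniruled over $T$.

b) Each non-zero $U_{p,m,q}$ has non-zero restriction to this fibre.

c) There are integers $\kappa(k)=o(k)$ and, for each $k$, functions $u_\beta\in\cO(T)V^{\kappa(k)}$ coming from $B$, indexed by $\beta\in\N^s$ with $|\beta|\leq k$, such that
\begin{equation}\label{eq:u}
(\dd_y^{[\beta']}u_\beta)(o)=\delta_{\beta\beta'}\qquad\text{for }|\beta'|\leq k.
\end{equation}

To obtain c), start from a very general point of $B$. A small piece $L$ of the leaf of $\cG_B$ through it satisfies the hypothesis of Proposition \ref{prop:interpolation}. Take for $o$ a very general point of $L$, so that a) and b) still hold. In the local ring $\cO$ at $o$ of the leaf of $\cF_B$ we get $\cO=\cP_{\kappa(k)}+I+\fm^{k+1}$, where $I$ is generated by the $y_i-y_i(o)$ with $i\leq s'$. These come from $\cO(T)$. Iterating gives $\cO=\cO(T)\cP_{\kappa(k)}+\fm^{k+1}$, which implies c).

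\smallskip
Let $F$ be a smooth projective model of $\psi^{-1}(o)$ and let $K_F$ be the divisor of $dx_1\wedge\cdots\wedge dx_d$. It is pseudo-effective by Theorem \ref{thm:bdpp}. Fix a very ample divisor $A$ on $F$ with $H^0(jA)=H^0(A)^j$ for all $j$. When $d=0$, all these divisors are zero and all spaces of sections are $\C$.

\begin{definition}
Let $\Sigma$ be the set of $(p,m,q,j)\in\N\times\Z\times\N\times\N$ such that $U_{p,m,q}|_F$ contains $\phi\,H^0(jA)$ for some non-zero $\phi\in\C(F)$. Let $\cC\subset\R^4$ be the closed convex cone spanned by $\Sigma$.
\end{definition}

\begin{lemma}\label{lem:cone}
i) The set $\Sigma$ is a semigroup, and it is stable under lowering $q$ or $j$ within $\N$.

ii) There is $q_*\geq1$ such that $(p,m,q+jq_*,0)\in\Sigma$ implies $(p,m,q,j)\in\Sigma$.

iii) The semigroup $\Sigma$ generates the group $\Z^4$.

iv) We have $m\geq\mu p$ on $\cC$, and $(1,\mu,0,0)\in\cC$.

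v) There is a complete curve $\Gamma\subset E$, contracted in $T$, such that on $\cC$
$$q\leq G_{p,m}\cdot\Gamma,\qquad\text{where }\ G_{p,m}:=p\,\pi^*D-(m-p\,a(E))E .$$
\end{lemma}
\begin{proof}
Point i) is clear. For ii), clear denominators to get $\phi\,H^0(A)\subset V^{q_*}|_F$ with $\phi\neq0$.

By b), we have $(p,m,q,0)\in\Sigma$ if and only if $U_{p,m,q}\neq0$. With (\ref{eq:mu}) this gives iv).

For iii), fix $q$ and lift a basis of $V^q$ to functions $g_i\in\C(X)$ with $v(g_i)=0$. Since $D$ is big, for every large $p$ there is $f\neq0$ such that all $fg_i$ and $ftg_i$ lie in $H_p$. Thus $(p,m,q,0)$ and $(p,m+1,q,0)$ lie in $\Sigma$ for $m=v(f)$. By i) and ii), the group generated by $\Sigma$ contains the last three basis vectors. Using two consecutive values of $p$, it contains the first one too.

For v), observe that $E$ is not a component of $G:=G_{p,m}+m\dv t$, and that $R_{p,m}$ is the image of $H^0(Y,\lfloor G\rfloor)$ in $\C(E)$. Let $0\neq f\in U_{p,m,q}$. Let $\Gamma$ be a general complete intersection curve, for a fixed polarization, in a general fibre of $E\to T$. Its numerical class does not depend on the choices. Some $g\in V$ is non-constant on $\Gamma$. Then $f$ and $fg^q$ are non-zero sections of $\lfloor G\rfloor|_\Gamma$ whose ratio has degree at least $q$. Hence $q\leq\lfloor G\rfloor\cdot\Gamma\leq G\cdot\Gamma$.
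\end{proof}

\subsection{Action of the Wronskian on the cone}
Let $k\geq1$. For $0\leq i\leq\ve k$ put $N_i:=N(d+s,k-i)$. Then $\sum N_i=N$, and $\sum iN_i=M$ if $\ve=1$.

\begin{lemma}\label{lem:step}
Let $j>k$. Suppose that $(p,m+i,q_i,j)\in\Sigma$ and $q_i>\kappa(k)$ for $0\leq i\leq\ve k$. Put $Q:=\sum N_i(q_i-\kappa(k))$. Then
$$\big((N+1)p+M,\ (N+1)m,\ Q+q_0,\ (N+1)j-1\big)\in\cC .$$
\end{lemma}
\begin{proof}
Let $\phi_iH^0(jA)\subset U_{p,m+i,q_i}|_F$ with $\phi_i\neq0$. Choose $h\in H^0((j-k)A)$, and $b_0,\ldots,b_d\in H^0(A)$ such that $\zeta:=(b_1/b_0,\ldots,b_d/b_0)$ has non-zero Jacobian $J$ with respect to $x$. (If $d=0$, then $J=1$.) For $\alpha\in\N^d$ with $|\alpha|\leq k$, choose
$$f_{\alpha i}\in U_{p,m+i,q_i}\qquad\text{with}\qquad f_{\alpha i}|_F=\phi_i\,h\,b_0^k\,\zeta^\alpha .$$
Using Wronskians for $\cF_E$, define
$$w:=\prod_{i=0}^{\ve k}W^{(x,y)}_{k-i}\big(f_{\alpha i}u_\beta:\ |\alpha|+|\beta|\leq k-i\big).$$

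\smallskip\noindent
{\bf Claim 1.} \emph{For every $g\in V$ we have $g^Qw\in R_{Np+M,Nm}$.}

The function $g^{q_i-\kappa(k)}f_{\alpha i}u_\beta$ belongs to $R_{p,m+i}$. Hence it is the restriction of a function $\tilde f_{\alpha\beta i}$ with $v(\tilde f_{\alpha\beta i})\geq0$ and $t^{m+i}\tilde f_{\alpha\beta i}\in H_p$. There are $N$ triples $(\alpha,\beta,i)$ with $|\alpha|+|\beta|+i\leq k$. By Lemmas \ref{lem:wronskian} and \ref{lem:regular},
$$t^{Nm}\,W_k^z\big(t^i\tilde f_{\alpha\beta i}\big)\in H_{Np+M}.$$
As $z$ is adapted to $E$, the last Wronskian can be restricted to $E$ entry by entry. If $\ve=0$, we get $g^Qw$ at once. If $\ve=1$, the restriction of $\dd_t^{[i']}\dd_{x,y}^{[\gamma]}(t^i\tilde f)$ is zero for $i'<i$, and it is $\dd_{x,y}^{[\gamma]}(\tilde f|_E)$ for $i'=i$. The matrix is thus block triangular, with diagonal blocks of sizes $N_i$, and its determinant is again $g^Qw$.

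\smallskip\noindent
{\bf Claim 2.} \emph{We have $w|_F=\phi\,h^N(b_0^{r+1}J)^M$, where $\phi:=\prod\phi_i^{N_i}$.}

By (\ref{eq:u}) and the Leibniz rule, $\dd_x^{[\alpha']}\dd_y^{[\beta']}(f_{\alpha i}u_\beta)$ vanishes on $F$ unless $\beta'\geq\beta$ in each coordinate. For $\beta'=\beta$ its restriction is $\dd_x^{[\alpha']}(f_{\alpha i}|_F)$. So
$$w|_F=\prod_{i,\beta}W^x_{k-i-|\beta|}\big(\phi_i\,h\,b_0^k\,\zeta^\alpha:\ |\alpha|\leq k-i-|\beta|\big).$$
By Lemma \ref{lem:wronskian} this is $\phi\,(hb_0^k)^N$ times a power of $J$. The exponent is the sum of $\alpha_1$ over all triples $(\alpha,\beta,i)$, which is $M$. Since $kN=(r+1)M$, the claim follows.

\smallskip
The function $b_0^{d+1}J$ is a section of $K_F+(d+1)A$. It does not vanish at the points where the section $b_0$ does not vanish and $\zeta$ is \'etale. As $A$ is very ample, every point of $F$ is of this kind for some choice of the $b_i$. Therefore the functions $h^N(b_0^{r+1}J)^M$ span a base point free system
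$$\Lambda\subset H^0(MK_F+NjA).$$
Let $\cW$ be the span of all the functions $w$, so that $\cW|_F=\phi\Lambda$. Let $V_Q$ be the span of the $g^Q$ with $g\in V$. For large $e$, the remark ending Section \ref{sec:setting}, applied to $F$ and to the projective space of $V$, gives
$$(\Lambda H^0(jA))^e=H^0\big(eMK_F+e(N+1)jA\big),\qquad (V_QV^{q_0})^e=V^{e(Q+q_0)}.$$
By the second equality and Claim 1,
$$(\cW\,U_{p,m,q_0})^e\subset U_{e((N+1)p+M),\ e(N+1)m,\ e(Q+q_0)}.$$
Finally $MK_F+A$ is big, because $K_F$ is pseudo-effective. So $e(MK_F+A)$ has a non-zero section for large $e$. By the first equality, the restriction of $(\cW\,U_{p,m,q_0})^e$ to $F$ contains a non-zero multiple of $H^0(e((N+1)j-1)A)$. Thus $e$ times the announced point lies in $\Sigma$.
\end{proof}

The losses in $q$ and $j$ disappear when $k$ tends to infinity.

\begin{proposition}\label{prop:step}
Let $c>0$ and let $\gamma=(p,m,q,j)$ be an interior point of $\cC$ with $j>(r+1)c$.

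1) If $\ve=0$, then $(p+c,m,q,j)\in\cC$.

2) If $\ve=1$ and $\gamma'=(p,m+(r+1)c,q',j)$ is also an interior point, then
$$\Big(p+c,\ m,\ \frac{rq+q'}{r+1},\ j\Big)\in\cC .$$
\end{proposition}
\begin{proof}
In case 1) set $\gamma'=\gamma$ and $q'=q$. Let $k$ be large and let $\lambda=k/((r+1)c)$. For $0\leq i\leq\ve k$ put $q_i=\lfloor\lambda(q+(q'-q)i/k)\rfloor$. The lattice points
$$(\lfloor\lambda p\rfloor,\ \lfloor\lambda m\rfloor+i,\ q_i,\ \lfloor\lambda j\rfloor)$$
stay at bounded distance from the segment $[\lambda\gamma,\lambda\gamma']$. By Theorem \ref{thm:semigroup} they belong to $\Sigma$. Moreover $\lfloor\lambda j\rfloor>k$, and $q_i>\kappa(k)$ because $q,q'>0$. Apply Lemma \ref{lem:step}, divide by $(N+1)\lambda$, and let $k\to\infty$. Since $M=Nc\lambda$ and $\kappa(k)=o(\lambda)$, and since $\sum iN_i=Nk/(r+1)$ when $\ve=1$, the limit is the announced point.
\end{proof}

\begin{proposition}\label{prop:key}
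1) If $\ve=1$ and $\mu>-1$, then $(1,\mu,q,0)\in\cC$ for some $q>0$.

2) In all cases $\mu\leq0$.
\end{proposition}
\begin{proof}
1) Let $\Omega$ be the projection of the interior of $\cC$ to the $(p,m)$-plane. By Lemma \ref{lem:cone} it has the form $\{p>0,\ \mu p<m<\mu'p\}$ with $\mu<\mu'\leq+\infty$. For $j\geq0$ put
$$\vp_j(p,m):=\sup\{q:(p,m,q,j)\in\cC\}.$$
Let $\Omega'$ be a relatively compact convex open subset of $\Omega$. If $j>0$ is small, the line $\{(p,m,q,j):q\in\R\}$ meets the interior of $\cC$ for every $(p,m)\in\Omega'$. Thus $\vp_j$ is positive and concave on $\Omega'$, it is finite by Lemma \ref{lem:cone} v), and the points with $0<q<\vp_j(p,m)$ are interior. By convexity, $\vp_j\to\vp_0$ as $j\to0$.

For $(p,m)\in\Omega'$ and small $c>0$, Proposition \ref{prop:step} gives
$$\vp_j(p+c,m)\geq\frac{r}{r+1}\,\vp_j(p,m)+\frac1{r+1}\,\vp_j(p,m+(r+1)c).$$
So $\dd_p\vp_j\geq\dd_m\vp_j$ wherever $\vp_j$ is differentiable. A concave function is locally Lipschitz, hence $\vp_j$ is non-decreasing in the direction $(1,-1)$. The same then holds for $\vp_0$ on all of $\Omega$.

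Let $\mu<m_1<m_2<\mu'$. Since $\mu>-1$, we may define $c>0$ by $1+c=(1+m_2)/(1+m_1)$. Then $(1,m_2)+c(1,-1)=(1+c)(1,m_1)$. As $\vp_0$ is homogeneous,
$$\vp_0(1,m_1)\geq\frac{1+m_1}{1+m_2}\,\vp_0(1,m_2).$$
When $m_1$ tends to $\mu$, the right hand side has a positive limit. This proves 1), because $\cC$ is closed.

\smallskip
2) Suppose $\ve=0$. By continuity, point 1) of Proposition \ref{prop:step} holds at every point of $\cC$ with $j>(r+1)c$. Start from an interior point and iterate with a fixed $c$. We get $m\geq\mu(p+\nu c)$ for every $\nu\in\N$, so $\mu\leq0$.

Suppose $\ve=1$. We may assume $\mu>-1$. By 1) and Lemma \ref{lem:cone} ii), the point $\gamma_0=(1,\mu,0,j)$ lies in $\cC$ for small $j>0$. Choose an interior point $\gamma_1=(1,m,q,j)$ with the same small $j$. The points $\gamma_\theta=(1-\theta)\gamma_0+\theta\gamma_1$ are interior for $0<\theta\leq1$. Fix a small $\theta'>0$, apply Proposition \ref{prop:step} to $\gamma_\theta$ and $\gamma_{\theta'}$, and let $\theta\to0$. We find a point of $\cC$ whose first two coordinates are $(1+c,\mu)$ with $c>0$. Hence $\mu\geq(1+c)\mu$.
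\end{proof}

\section{Main result: Rational curves on exceptional and fixed divisors}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $X$ be a normal complex variety of dimension at least two, $\cF$ a foliation of positive rank on $X$, and $\Delta$ an effective $\Q$-divisor such that $D=K_\cF+\Delta$ is $\Q$-Cartier. Let $E$ be a prime divisor over $X$.

\smallskip
1) If $E$ is exceptional and $a(E)+\ve(E)>0$, then $\cF_E$ is uniruled over $X$.

\smallskip
2) Suppose that $X$ is projective, that $D$ is pseudo-effective, and that
$$\sigma_E(D)+a(E)+\ve(E)>0 .$$
Then $\cF_E$ is uniruled in each of the following cases:

i) $D$ is big and the centre of $E$ lies in $\bB_+(D)$;

ii) $\sigma_E(D)>0$.
\end{theorem}

Theorem \ref{thm:simple} is the case $\Delta=0$, since then $a(E)=0$ for every prime divisor $E$ of $X$.

\begin{proof}
1) We may assume that $X$ is affine, and we take $T=X$. Suppose that $\cF_E$ is not uniruled over $X$. The Hypothesis of Section \ref{sec:cone} holds, and $\mu=a(E)$.

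If $\ve(E)=0$, then $\mu>0$, which contradicts Proposition \ref{prop:key}. If $\ve(E)=1$, that proposition gives $(1,a(E),q,0)\in\cC$ with $q>0$. But Lemma \ref{lem:cone} v) gives $q\leq\pi^*D\cdot\Gamma=0$, because $\Gamma$ is contracted in $X$.

\medskip
2) i) Take for $T$ a point and suppose that $\cF_E$ is not uniruled. Write $\sigma=\sigma_E(D)$, so that $\mu=\sigma+a(E)$. Proposition \ref{prop:key} excludes $\ve(E)=0$, and gives $(1,\mu,q,0)\in\cC$ with $q>0$. Hence there are non-zero spaces $U_{p_\nu,m_\nu,q_\nu}$ with $m_\nu/p_\nu\to\mu$ and $q_\nu/p_\nu\to q$.

Let $l=\dim E$. The space $R_{ep_\nu,em_\nu}$ contains a non-zero multiple of $V^{eq_\nu}$, so its dimension is at least $(eq_\nu)^l/l!$. As seen in the proof of Lemma \ref{lem:cone}, it is the restricted linear series of a divisor linearly equivalent to $eG_{p_\nu,m_\nu}$. Therefore
$$\vol_{Y|E}\big(G_{p_\nu,m_\nu}/p_\nu\big)\geq(q_\nu/p_\nu)^l\longrightarrow q^l>0 .$$
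The divisors $G_{p_\nu,m_\nu}/p_\nu$ tend to $G:=\pi^*D-\sigma E$. This divisor is big, as its multiples have the same sections as those of $D$. By Theorem \ref{thm:restricted}, $E$ is not contained in $\bB_+(G)$.

If $\sigma=0$, this contradicts the inclusion $\pi^{-1}(\bB_+(D))\subset\bB_+(\pi^*D)$ of \cite[Proposition 2.3]{BBP}. If $\sigma>0$, choose a rational number $\sigma'>0$ slightly smaller than $\sigma$. Then $E$ is not contained in $\bB_+(\pi^*D-\sigma'E)$. This gives $\sigma_E(D)\leq\sigma'$, which is absurd.

\smallskip
ii) Let $H$ be a very ample divisor not containing the centre of $E$. Replace $\Delta$ by $\Delta+\eta H$ with $\eta>0$ rational and small. The discrepancy $a(E)$ is unchanged, $D$ becomes big, and both strict inequalities persist. Since $\sigma_E(D)>0$, the centre of $E$ lies in $\bB_+(D)$, and i) applies.
\end{proof}

\begin{corollary}\label{cor:invariant}
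Let $X$ be smooth and projective and let $K_\cF$ be pseudo-effective. Let $S\subset\bB_-(K_\cF)$ be an invariant subvariety, not contained in the singular locus of $\cF$. Then through a general point of $S$ there passes a rational curve contained in $S$ and tangent to $\cF$.
\end{corollary}
\begin{proof}
Let $E$ be the divisor dominating $S$ in the blow-up of $S$. The inclusion $S\subset\bB_-(K_\cF)$ means that $\sigma_E(K_\cF)>0$ (apply \cite[Proposition 2.8]{ELMNP1} to $K_\cF+\eta H$). Near a general point of $S$, the foliation is given by a projection $\C^r\times\C^c\to\C^c$, and $S=\C^r\times S'$ with $S'$ smooth. The blow-up only modifies the second factor. So $E$ is invariant, $a(E)=0$, and the general leaves of $\cF_E$ are locally mapped isomorphically onto leaves of $\cF$. Theorem \ref{thm:main} provides rational curves on $E$, and their images are the required curves.
\end{proof}

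\begin{remark}\label{rem:sharp}
Point 1) of Theorem \ref{thm:main} fails when $a(E)+\ve(E)=0$, for either value of $\ve(E)$. Blow up the origin. For the radial foliation of $\C^2$ we have $a(E)=-1$ and $\ve(E)=1$, and $\cF_E$ has rank zero. For $x\dd_x+\sqrt2\,y\dd_y+\sqrt3\,z\dd_z$ on $\C^3$ we have $a(E)=\ve(E)=0$, and the general leaf of $\cF_E$ is Zariski dense in the projective plane $E$.
\end{remark}

\appendix
\section{Varieties in positive characteristic}\label{sec:charp}

We now work over an algebraically closed field of any characteristic, and $a(E)$ is the usual discrepancy. Uniruled varieties are not required to be separably uniruled.

\begin{theorem}\label{thm:charp}
Let $X$ be a normal variety of dimension at least two and $\Delta$ an effective $\Q$-divisor such that $D=K_X+\Delta$ is $\Q$-Cartier. Let $E$ be a prime divisor over $X$ which is birational to a smooth projective variety. Then $E$ is uniruled in each of the following cases:

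i) $E$ is exceptional and $a(E)>-1$;

ii) $X$ is projective, $D$ is pseudo-effective and $\sigma_E(D)+a(E)>0$.
\end{theorem}

The assumption on $E$ holds when $\dim X\leq4$, by resolution of singularities in dimension at most three \cite{CoP}.

\begin{proof}
Suppose that a smooth projective model $F$ of $E$ is not uniruled. Theorem \ref{thm:bdpp} remains true: it follows from the Miyaoka--Mori criterion \cite{MM} and the duality between pseudo-effective divisors and movable curves, proved in every characteristic in \cite[Theorem 2.22]{FL}. So $K_F$ is pseudo-effective.

In case i) take $X$ affine and $T=X$. In case ii) take for $T$ a point, and make $D$ big as in the proof of Theorem \ref{thm:main}. Realize $E$ on a normal model $Y$, projective over $X$. We repeat Sections \ref{sec:wronskian} and \ref{sec:cone} for $\cF=T_X$, with $\ve=1$ and three changes.

\smallskip\noindent
$\bullet$ Leaf coordinates are separating transcendence bases, and $\dd^{[\alpha]}$ is the Hasse derivative. A normal variety is smooth at the generic point of each prime divisor. \'Etale coordinates there are adapted, in the sense that their Hasse derivatives preserve the local ring. Section \ref{sec:wronskian} only uses Taylor polynomials and is unchanged.

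\smallskip\noindent
$\bullet$ We take for $B$ a point and for $x$ a separating transcendence basis of the function field of $E$. Then $s=0$, $\kappa(k)=0$ and $u_0=1$. Neither Section \ref{sec:interpolation} nor a very general point is needed.

\smallskip\noindent
$\bullet$ In Lemma \ref{lem:cone} v) we use an alteration $\rho:Y'\to Y$ with $Y'$ smooth and projective over $T$ \cite{dJ}. Let $E'\subset Y'$ be a prime divisor dominating $E$, with ramification index $n'$. Pull the functions back to $Y'$ and take the curve $\Gamma$ in a general fibre of $E'\to T$. The same proof gives, on $\cC$,
\begin{equation}\label{eq:alteration}
q\leq\big(p\,\rho^*\pi^*D-n'(m-p\,a(E))E'\big)\cdot\Gamma .
\end{equation}

\smallskip
The proofs of Lemma \ref{lem:step} and of Propositions \ref{prop:step} and \ref{prop:key} do not depend on the characteristic. In case ii), Proposition \ref{prop:key} gives $\sigma_E(D)+a(E)=\mu\leq0$, a contradiction. In case i) it gives $(1,a(E),q,0)\in\cC$ with $q>0$. This contradicts (\ref{eq:alteration}), since $\Gamma$ is contracted in $X$.
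\end{proof}

\end{document}
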